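\documentclass[a4paper,reqno]{amsart}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem*{main theorem}{Main Theorem}
\newtheorem{step}{Step}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Isom}{\mathrm{Isom}}

\begin{document}
\title[The degree of maps into locally symmetric spaces]{The degree of maps into closed locally symmetric spaces of even dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

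\begin{abstract}
We extend Kneser's inequality from surfaces to closed locally symmetric spaces $N$ of noncompact type and dimension $2n$: if a closed manifold $M$ with sofic fundamental group maps to $N$ with degree $d$, then its $n$-th $L^{2}$-Betti number is at least $|d\cdot\chi(N)|$. When $N$ is covered by a product of copies of $\HH^{2}$ and $\HH^{4}$, we need no hypothesis on $M$. In particular, the degree of a map between two such locally symmetric spaces is bounded by the ratio of their Euler characteristics. These statements follow from a sharp bound on the volume of representations.
\end{abstract}
\maketitle

\section{Introduction}

We prove a sharp bound for the Euler number, and hence for the volume, of a representation in the isometry group of a symmetric space. The manifold carrying the representation need not have any geometric structure.

\begin{main theorem}
Let $X$ be a symmetric space of noncompact type of dimension $2n$, and let $M$ be a closed, connected, oriented, smooth $2n$-manifold. Suppose that one of the following holds:
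\begin{enumerate}
\item the group $\pi_{1}(M)$ is sofic, for instance residually finite;
\item the space $X$ is a product of copies of $\HH^{2}$ and $\HH^{4}$.
\end{enumerate}
Then every representation $\rho:\pi_{1}(M)\rightarrow\Isom^{+}(X)$ satisfies
\[
|\chi(\rho)|\leq b_{n}^{(2)}(M).
\]
\end{main theorem}

Here $b_{n}^{(2)}(M)$ is the $n$-th $L^{2}$-Betti number of the universal cover $\widetilde{M}$ (see \cite{Lu02}). To define $\chi(\rho)$, choose a smooth $\rho$-equivariant map $F:\widetilde{M}\rightarrow X$. The bundle $F^{\ast}TX$ descends to an oriented bundle $T_{\rho}$ over $M$, and $\chi(\rho)$ is its Euler number. If $\omega_{X}$ is the volume form of $X$, then the Euler form of $X$ is a constant multiple $c_{X}\omega_{X}$, so that
\[
\chi(\rho)=c_{X}\Vol(\rho),\qquad\text{where}\quad\Vol(\rho)=\int_{M}F^{\ast}\omega_{X}.
\]
The constant $c_{X}$ is nonzero precisely when the compact quotients of $X$ have nonzero Euler characteristic. For $n=1$, the Main Theorem is the inequality of Milnor and Wood \cite{Mi58,Wo71} for $\mathrm{PSL}_{2}\RR$.

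If $M$ is itself covered by $X$, then $b_{n}^{(2)}(M)=|\chi(M)|$ by a theorem of Borel \cite{Bo85}. The holonomy representation thus realizes equality, and the inequality is sharp for every $X$ with $c_{X}\neq0$.

Kneser \cite{Kn30} showed that a map $f:M\rightarrow N$ between closed, oriented hyperbolic surfaces satisfies $|\deg f|\cdot|\chi(N)|\leq|\chi(M)|$. Our first application is the corresponding statement in all even dimensions. From now on, all manifolds are smooth, connected and oriented, and locally symmetric spaces are of noncompact type.

\begin{theorem}
\label{Thm: Kneser}Let $f:M\rightarrow N$ be a continuous map between closed $2n$-manifolds, with $N$ locally symmetric. If $\pi_{1}(M)$ is sofic, or if $N$ is covered by a product of copies of $\HH^{2}$ and $\HH^{4}$, then
\[
|\deg f|\cdot|\chi(N)|\leq b_{n}^{(2)}(M).
\]
\end{theorem}

\begin{proof}
Let $\rho$ be the composition of $f_{\ast}$ with the holonomy of $N$. Then $T_{\rho}\cong f^{\ast}TN$, whose Euler number is $\deg f\cdot\chi(N)$.
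\end{proof}

Whether Kneser's inequality holds for all maps between closed aspherical manifolds is recorded as an open question in \cite[Problem 2.10]{Ne26}. In dimension $4$ the question goes back, as far as we know, to Edmonds. Theorem \ref{Thm: Kneser} answers it for locally symmetric targets as soon as the $L^{2}$-Betti numbers of $M$ are concentrated in the middle degree and one of its two hypotheses holds, since then $b_{n}^{(2)}(M)=|\chi(M)|$. Locally symmetric spaces have this property and have residually finite fundamental groups, so we obtain:

\begin{corollary}
\label{Cor: loc symm}Every continuous map $f:M\rightarrow N$ between closed locally symmetric spaces of the same dimension satisfies
\[
|\deg f|\cdot|\chi(N)|\leq|\chi(M)|.
\]
\end{corollary}

By \cite{Gr91}, one can also take for $M$ any K\"{a}hler hyperbolic manifold with sofic fundamental group. In dimension $4$, the recent preprint \cite{OA26} proves that the $L^{2}$-Betti numbers of every closed aspherical manifold vanish outside degree $2$. This result is used only in the next corollary.

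\begin{corollary}
\label{Cor: dim 4}Let $M$ be any closed aspherical $4$-manifold, and let $N$ be a closed manifold covered by $\HH^{2}\times\HH^{2}$ or by $\HH^{4}$. Every continuous map $f:M\rightarrow N$ satisfies
\[
|\deg f|\cdot\chi(N)\leq\chi(M).
\]
If $\pi_{1}(M)$ is sofic, the same holds when $N$ is a complex hyperbolic surface.
\end{corollary}

The usual bound on degrees is Gromov's inequality $|\deg f|\cdot\Vert N\Vert\leq\Vert M\Vert$ for the simplicial volume \cite{Gr82}. To make it explicit one needs the value of the simplicial volume. Among closed locally symmetric spaces, this value is known only for hyperbolic manifolds and for manifolds covered by $\HH^{2}\times\HH^{2}$, where Bucher-Karlsson \cite{Bu08} proved that $\Vert N\Vert=6\chi(N)$. For a representation in $\mathrm{PSL}_{2}\RR\times\mathrm{PSL}_{2}\RR$, her theorem and ours give respectively
\[
|\Vol(\rho)|\leq\frac{2\pi^{2}}{3}\Vert M\Vert\qquad\text{and}\qquad|\Vol(\rho)|\leq4\pi^{2}\,b_{2}^{(2)}(M).
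\]
The two bounds agree when $M$ is covered by $\HH^{2}\times\HH^{2}$, but the second can be much stronger. A closed hyperbolic $4$-manifold has $\Vert M\Vert=4\pi^{2}\chi(M)/(3v_{4})$, where $v_{4}=0.2688\ldots$ is the volume of the regular ideal simplex. For a map from such a manifold to a manifold $N$ covered by $\HH^{2}\times\HH^{2}$, Corollary \ref{Cor: loc symm} therefore gives
\[
\Vert M\Vert\geq\frac{2\pi^{2}}{9v_{4}}\,|\deg f|\cdot\Vert N\Vert\geq8\,|\deg f|\cdot\Vert N\Vert.
\]
Maps of this kind with nonzero degree exist for every $N$, by \cite{Ga13}.

Our proofs apply to every regular cover of $M$ on which the representation becomes trivial. This gives a statement about ordinary Betti numbers which holds for all $M$ and all locally symmetric $N$.

\begin{corollary}
\label{Cor: towers}Let $f:M\rightarrow N$ be a continuous map between closed $2n$-manifolds, with $N$ locally symmetric. Let $\Gamma_{1}>\Gamma_{2}>\cdots$ be normal subgroups of finite index of $\pi_{1}(N)$ with trivial intersection, and let $M_{i}\rightarrow M$ be the cover corresponding to $f_{\ast}^{-1}(\Gamma_{i})$, of degree $d_{i}$. Then
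\[
\lim_{i\rightarrow\infty}\frac{b_{n}(M_{i})}{d_{i}}\geq|\deg f|\cdot|\chi(N)|.
\]
\end{corollary}

When $M$ and $N$ have the same universal cover, Corollary \ref{Cor: loc symm} follows from the proportionality principle and the positivity of the simplicial volume \cite{LaSc06}. Sharp inequalities for the volume of representations were likewise known when $M$ is modeled on $X$, see \cite{BCG07,KiKi14}, and \cite{BuGe11} for products of hyperbolic planes. The entropy method of \cite{BCG07} also treats other domains, in terms of their volume and entropy. In higher rank, Connell and Farb \cite{CoFa03} bound degrees by ratios of volumes up to a dimensional constant.

The work closest to ours in method is Gromov's \cite[\S 8]{Gr96}. He used the signature of flat indefinite Hermitian bundles \cite{Lus72,Me72}, including bundles coming from spin representations, to bound the Morse number of a manifold from below by a multiple of its degree over a locally symmetric space with nonzero Euler characteristic. We start from the same idea and add two points.

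The first is that the spinors of the adjoint representation lose nothing: their signature is exactly their rank times $\chi(\rho)$, up to sign. The second is the passage from twisted to untwisted $L^{2}$-Betti numbers. That these differ only by the rank of the twisting bundle was asked by L\"{u}ck \cite{Lu18}, and proved for locally indicable groups by Kielak and Sun \cite{KiSu} and for sofic groups by Boschheidgen and Jaikin-Zapirain \cite{BoJa}. We use the latter theorem under hypothesis (1). Under hypothesis (2) it is not available. We then induce the representation through a right-angled reflection lattice, and bend the spinors, with a complex bending parameter, until they become unitary.

Several questions are left open. We do not remove hypothesis (1) for the remaining symmetric spaces, we do not characterize the case of equality, and we do not treat arbitrary aspherical targets. Nor does the method compute new simplicial volumes.

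Section \ref{Section: signature} collects the facts we need about signatures with coefficients in a finite von Neumann algebra. In Section \ref{Section: spinors} we compute the Chern character of the spinor bundle. Section \ref{Section: sofic} contains the proofs of case (1) of the Main Theorem and of Corollary \ref{Cor: towers}, and Section \ref{Section: products} the proof of case (2).

\section{The signature with coefficients in a von Neumann algebra\label{Section: signature}}

In the rest of the paper, $M$ is a closed $2n$-manifold and $\pi$ is a quotient of $\pi_{1}(M)$. We write $M_{\pi}$ for the corresponding regular cover and $b_{n}^{(2)}(M;\pi)$ for its $n$-th $L^{2}$-Betti number. The Main Theorem concerns the case $\pi=\pi_{1}(M)$.

If $\pi^{\prime}<\pi$ has finite index $d$, then replacing $(M,\pi)$ by $(M_{\pi}/\pi^{\prime},\pi^{\prime})$ multiplies both $b_{n}^{(2)}(M;\pi)$ and all Euler numbers by $d$. We may therefore pass to subgroups of finite index whenever convenient.

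\subsection*{Twisted Betti numbers}

Let $\cN$ be a von Neumann algebra with a faithful normal trace $\tau$ such that $\tau(1)=1$. An $a\times b$ matrix $A$ over $\cN$ acts by left multiplication from $L^{2}(\cN)^{b}$ to $L^{2}(\cN)^{a}$. Its rank $\rk A$ is the von Neumann dimension of the closure of its image. The rank is additive on block diagonal matrices, and $\rk(AB)\leq\min\{\rk A,\rk B\}$. It is also the mass given to $(0,\infty)$ by the spectral measure of $A^{\ast}A$. In particular, it is determined by the moments $(\mathrm{Tr}\otimes\tau)((A^{\ast}A)^{j})$, for $j\geq1$.

Fix a triangulation of $M$, with $c_{q}$ simplices of dimension $q$, and a lift of each simplex to $M_{\pi}$. The coboundary operators with coefficients in any $\pi$-module are then given by $c_{q+1}\times c_{q}$ matrices $D_{q}$ over $\mathbb{Z}\pi$. For a homomorphism $\alpha:\pi\rightarrow\mathrm{GL}_{k}(\cN)$, the reduced cohomology of $M$ in degree $n$ with coefficients in $L^{2}(\cN)^{k}$ has dimension
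\begin{equation}
b_{n}(\alpha)=k\,c_{n}-\rk\alpha(D_{n})-\rk\alpha(D_{n-1}).\label{Equ: Betti}
\end{equation}
The regular representation $\lambda$ of $\pi$ in its group von Neumann algebra gives $b_{n}(\lambda)=b_{n}^{(2)}(M;\pi)$.

\subsection*{Twisted signatures}

Let $J$ be a self-adjoint involution of $\CC^{k}$. Denote by $U(J)$ and $U(J,\cN)$ the groups of invertible $k\times k$ matrices $g$, over $\CC$ and over $\cN$ respectively, such that $g^{\ast}Jg=J$.

A homomorphism $\theta:\pi\rightarrow U(J)$ defines a flat bundle over $M$ with a parallel Hermitian form. This bundle is the orthogonal sum of a positive and a negative subbundle $V_{\theta}^{+}$ and $V_{\theta}^{-}$, which are in general not flat. Let
\[
\mathcal{L}(M)=\prod_{i}\frac{x_{i}/2}{\tanh(x_{i}/2)}=1+(\text{terms of positive degree}),
\]
where the $x_{i}$ are the formal roots of $TM$.

The following proposition combines the signature theorem of Lusztig and Meyer \cite{Lus72,Me72} with the $L^{2}$-index theorem.

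\begin{proposition}
\label{Prop: signature}To each homomorphism $\alpha:\pi\rightarrow U(J,\cN)$ one can assign a real number $\sign(\alpha)$ with the following properties.
\begin{enumerate}
\item $|\sign(\alpha)|\leq b_{n}(\alpha)$.
\item $\sign(\alpha)$ is invariant under conjugation by $U(J,\cN)$. It is constant along any path $\alpha_{t}$ such that $t\mapsto\alpha_{t}(\gamma)$ is smooth in norm for each $\gamma\in\pi$.
\item If $\alpha(\gamma)=\theta(\gamma)\otimes u_{\gamma}$, where $\theta:\pi\rightarrow U(J)$ and $u$ is a homomorphism from $\pi$ to the unitary group of $\cN$, then
\[
\sign(\alpha)=2^{n}\left\langle (\ch V_{\theta}^{+}-\ch V_{\theta}^{-})\,\mathcal{L}(M),[M]\right\rangle .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We use two known results on smooth bundles of finitely generated projective Hilbert $\cN$-modules over a closed Riemannian manifold.

The first is the Hodge--de Rham theorem (\cite{Do77}, and \cite{Sh98} for arbitrary monodromy). For a flat bundle with any smooth metric, the space of $L^{2}$-harmonic $q$-forms has the same von Neumann dimension as the reduced simplicial cohomology in degree $q$.

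The second is the index theorem of Mishchenko and Fomenko \cite{MiFo79}, in the form given in \cite{Sc05}. The $L^{2}$-kernel and $L^{2}$-cokernel of an elliptic differential operator between such bundles have finite dimension. The difference of these dimensions, the index, depends only on the principal symbol and is additive under direct sums. If the symbol is $\sigma\otimes\mathrm{Id}_{\mathcal{W}}$, with $\sigma$ an ordinary elliptic symbol, the index depends only on $\sigma$ and on the isomorphism class of $\mathcal{W}$. If moreover $\mathcal{W}=W\otimes\mathcal{U}$, where $W$ is an ordinary vector bundle and $\mathcal{U}$ is flat and unitary with fiber $\cN$, then it equals the ordinary index of $\sigma\otimes\mathrm{Id}_{W}$. The last statement is the $L^{2}$-index theorem of Atiyah \cite{At76}.

Let $\cV$ be the flat bundle with fiber $\cN^{k}$ and monodromy $\alpha$, and let $h$ be its parallel Hermitian form. With respect to an auxiliary metric, $h$ is given by an invertible self-adjoint endomorphism. The sign $I$ of this endomorphism is an involution for which $h(I\cdot,\cdot)$ is a metric, and we use this new metric from now on. Write $\cV=\cV^{+}\oplus\cV^{-}$ for the eigenbundles of $I$.

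Choose a Riemannian metric on $M$, and define an involution on $\cV$-valued forms by
\[
\varepsilon=i^{q(q-1)+n}\ast\otimes\, I\quad\text{in degree }q.
\]
Since $h$ is parallel, Stokes' formula gives $d^{\ast}=-\varepsilon d\varepsilon$. Hence $d+d^{\ast}$ anticommutes with $\varepsilon$. We define $\sign(\alpha)$ as the index of $d+d^{\ast}$, viewed as an operator from the $(+1)$-eigenspace of $\varepsilon$ to its $(-1)$-eigenspace.

The kernel of $d+d^{\ast}$ is the sum of the spaces $\mathcal{H}^{q}$ of harmonic forms, and $\varepsilon$ exchanges $\mathcal{H}^{q}$ with $\mathcal{H}^{2n-q}$. For $q<n$, the two eigenspaces of $\varepsilon$ in $\mathcal{H}^{q}\oplus\mathcal{H}^{2n-q}$ thus have the same dimension. So $\sign(\alpha)$ is the difference of the dimensions of two complementary submodules of $\mathcal{H}^{n}$. As $\mathcal{H}^{n}$ has dimension $b_{n}(\alpha)$, this proves (1).

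If $\sigma$ is the symbol of the signature operator of $M$, our operator has symbol $(\sigma\otimes\mathrm{Id}_{\cV^{+}})\oplus(\sigma^{\ast}\otimes\mathrm{Id}_{\cV^{-}})$. Its index thus depends only on the isomorphism classes of $\cV^{+}$ and $\cV^{-}$. A path $\alpha_{t}$ defines a bundle with a nondegenerate Hermitian form over $M\times[0,1]$, which splits in the same way, so these isomorphism classes do not depend on $t$. For constant paths this shows that they do not depend on the auxiliary metric either. Conjugation does not change $(\cV,h)$ up to isomorphism, and (2) follows.

In the situation of (3), we can take $\cV^{\pm}=V_{\theta}^{\pm}\otimes\mathcal{U}$, where $\mathcal{U}$ is the flat bundle with monodromy $u$. It remains to recall that the signature operator with coefficients in a vector bundle $W$ has index $2^{n}\langle\ch(W)\mathcal{L}(M),[M]\rangle$, by the Atiyah--Singer theorem \cite{AtSi68}.
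\end{proof}

\section{The spinors of a flat $\SO^{0}(2m,q)$-bundle\label{Section: spinors}}

Let $E$ be a real vector space with a symmetric bilinear form $B$ of signature $(2m,q)$, where $m\geq1$. Choose an orthogonal basis $e_{1},\ldots,e_{2m},f_{1},\ldots,f_{q}$ with $B(e_{a},e_{a})=1$ and $B(f_{b},f_{b})=-1$. Let $V$ be the complexified Clifford algebra of $E$, with the convention $v^{2}=B(v,v)$. Its dimension is $k=2^{2m+q}$.

We denote by $\Spin^{0}(E)$ the connected subgroup of $V^{\times}$ whose Lie algebra is spanned by the products $vw$ of two orthogonal vectors of $E$. Conjugation on $E$ makes it a double cover of the identity component $\SO^{0}(E)$ of the orthogonal group, with kernel $\{\pm1\}$. Elements of $V$ act on $V$ by left multiplication.

Give $V$ the Hermitian inner product for which the standard monomials in the basis vectors are orthonormal. Each basis vector permutes these monomials up to sign. Consequently $e_{a}$, which has square $1$, is self-adjoint, and $f_{b}$, which has square $-1$, is skew-adjoint. The element
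\[
J=i^{m}e_{1}\cdots e_{2m}
\]
is unitary and has square $1$, so it is a self-adjoint involution. It anticommutes with each $e_{a}$ and commutes with each $f_{b}$.

\begin{lemma}
\label{Lemma: form}If $v\in E$ satisfies $B(v,v)=1$, then $v^{\ast}Jv=-J$. Moreover, $\Spin^{0}(E)$ is contained in $U(J)$.
\end{lemma}

\begin{proof}
The relations just listed show that $v^{\ast}J=-Jv$ for each basis vector $v$, and therefore for every $v$ in $E$. Multiplying on the right by $v$ gives the first assertion. If $v$ and $w$ are orthogonal, then $(vw)^{\ast}J=Jwv=-Jvw$, so that $vw$ belongs to the Lie algebra of $U(J)$.
\end{proof}

A homomorphism $\rho:\pi\rightarrow\SO^{0}(E)$ defines a flat bundle $E_{\rho}$ over $M$. Its maximal positive subbundles are all isomorphic, and are oriented by $e_{1}\wedge\cdots\wedge e_{2m}$. We write $E_{\rho}^{+}$ for any of them and $e(E_{\rho}^{+})\in H^{2m}(M,\RR)$ for its Euler class.

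\begin{proposition}
\label{Prop: character}If $\theta:\pi\rightarrow\Spin^{0}(E)$ is a lift of $\rho$, then
\[
\ch V_{\theta}^{+}-\ch V_{\theta}^{-}=\pm\frac{k}{2^{m}}\,e(E_{\rho}^{+})+(\text{terms of degree}>2m).
\]
\end{proposition}

\begin{proof}
Reduce the structure group to the maximal compact subgroup $K$ of $\Spin^{0}(E)$ lying over $\SO(2m)\times\SO(q)$. This group is connected and commutes with $J$. The bundles $V_{\theta}^{\pm}$ are associated to the representations of $K$ on the two eigenspaces of $J$. The difference of their characters at $t\in K$ is the trace of left multiplication by $Jt$ on $V$, which is $k$ times the scalar part of $Jt$.

A maximal torus of $K$ consists of the elements
\[
t=\prod_{a=1}^{m}\Bigl(\cos\frac{x_{a}}{2}+\sin\frac{x_{a}}{2}\,e_{2a-1}e_{2a}\Bigr)\prod_{b=1}^{\lfloor q/2\rfloor}\Bigl(\cos\frac{y_{b}}{2}+\sin\frac{y_{b}}{2}\,f_{2b-1}f_{2b}\Bigr).
\]
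Such an element rotates the corresponding planes of $E$ by the angles $\pm x_{a}$ and $\pm y_{b}$. Since $(e_{2a-1}e_{2a})^{2}=-1$, the scalar part of $Jt$ is
\[
(-i)^{m}\prod_{a}\sin\frac{x_{a}}{2}\prod_{b}\cos\frac{y_{b}}{2}.
\]
Let $\xi_{a}$ and $\eta_{b}$ be the formal roots of the positive and negative parts of $E_{\rho}$. They correspond to the weights $ix_{a}$ and $iy_{b}$, up to sign. Thus
\[
\ch V_{\theta}^{+}-\ch V_{\theta}^{-}=\pm k\prod_{a}\sinh\frac{\xi_{a}}{2}\prod_{b}\cosh\frac{\eta_{b}}{2}.
\]
The term of lowest degree is $\pm k2^{-m}\xi_{1}\cdots\xi_{m}$, and $\xi_{1}\cdots\xi_{m}=e(E_{\rho}^{+})$.
\end{proof}

Lifts always exist after passing to a subgroup of finite index:

\begin{lemma}
\label{Lemma: lift}Let $G\rightarrow\overline{G}$ be a surjective homomorphism with finite kernel, where $G$ is a linear group. Every homomorphism $\rho:\pi\rightarrow\overline{G}$ lifts to $G$ on a subgroup of finite index of $\pi$.
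\end{lemma}

\begin{proof}
The preimage of $\rho(\pi)$ in $G$ is finitely generated and linear, hence residually finite by Malcev's theorem. It therefore has a subgroup of finite index meeting the kernel trivially. This subgroup maps isomorphically onto a subgroup of finite index of $\rho(\pi)$.
\end{proof}

\section{The Main Theorem for sofic groups\label{Section: sofic}}

We use the theorem of Boschheidgen and Jaikin-Zapirain \cite[Theorem 1.1]{BoJa}: if $\pi$ is sofic, $\theta:\pi\rightarrow\mathrm{GL}_{k}(\CC)$ is a homomorphism and $A$ is a matrix over $\CC\pi$, then
\begin{equation}
\rk(\theta\otimes\lambda)(A)=k\cdot\rk\lambda(A).\label{Equ: twisting}
\end{equation}

\begin{theorem}
\label{Thm: sofic}Suppose that $\pi$ is sofic. Let $X$ be a symmetric space of noncompact type of dimension $2n$. Every homomorphism $\rho:\pi\rightarrow\Isom^{+}(X)$ satisfies $|\chi(\rho)|\leq b_{n}^{(2)}(M;\pi)$.
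\end{theorem}

\begin{proof}
Subgroups of sofic groups are sofic, and $\Isom(X)$ has finitely many components. We may thus assume that $\rho$ takes its values in the identity component $G$ of $\Isom(X)$.

Let $E$ be the Lie algebra of $G$, endowed with its Killing form. Each point $x$ of $X$ gives a Cartan decomposition $E=\mathfrak{k}_{x}\oplus\mathfrak{p}_{x}$, in which $\mathfrak{p}_{x}$ is a maximal positive subspace, identified with $T_{x}X$ in a $G$-equivariant way. So $E$ has signature $(2n,q)$ for some $q$. The homomorphism $\mathrm{Ad}\circ\rho$ takes its values in $\SO^{0}(E)$, and the positive part of the associated flat bundle is $T_{\rho}$. By Lemma \ref{Lemma: lift}, we may assume that $\mathrm{Ad}\circ\rho$ has a lift $\theta:\pi\rightarrow\Spin^{0}(E)\subset U(J)$.

Apply Proposition \ref{Prop: character} with $m=n$. As $M$ has dimension $2n$, the terms of higher degree vanish, and only the constant term of $\mathcal{L}(M)$ contributes to Proposition \ref{Prop: signature}(3). We get
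\[
|\sign(\theta\otimes\lambda)|=2^{n}\cdot\frac{k}{2^{n}}\,|\chi(\rho)|=k\,|\chi(\rho)|.
\]
On the other hand, (\ref{Equ: Betti}) and (\ref{Equ: twisting}) show that $b_{n}(\theta\otimes\lambda)=k\,b_{n}^{(2)}(M;\pi)$. Proposition \ref{Prop: signature}(1) now gives the theorem.
\end{proof}

Taking $\pi=\pi_{1}(M)$ proves case (1) of the Main Theorem. Note that the symmetric space entered only through the flat bundle of which $T_{\rho}$ is the positive part. For $\pi_{1}(M)$ sofic, the inequality of Theorem \ref{Thm: Kneser} therefore holds for every closed $N$ whose tangent bundle is the positive part of a flat $\SO^{0}(2n,q)$-bundle.

\begin{proof}[Proof of Corollary \ref{Cor: towers}]
Take for $\pi$ the image of $f_{\ast}$. It is residually finite, hence sofic. The subgroups $\pi\cap\Gamma_{i}$ are normal, of finite index, and have trivial intersection. By L\"{u}ck's approximation theorem \cite{Lu94}, the ratios $b_{n}(M_{i})/d_{i}$ converge to $b_{n}^{(2)}(M;\pi)$. Apply Theorem \ref{Thm: sofic} to the inclusion of $\pi$ in $\Isom^{+}(\widetilde{N})$, whose Euler number is $\deg f\cdot\chi(N)$.
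\end{proof}

\section{The Main Theorem for products of $\HH^{2}$ and $\HH^{4}$\label{Section: products}}

In this section the group $\pi$ is arbitrary. We prove the following statement, which contains case (2) of the Main Theorem.

\begin{theorem}
\label{Thm: products}Let $X=\HH^{2m_{1}}\times\cdots\times\HH^{2m_{l}}$, where $m_{j}\in\{1,2\}$ and $m_{1}+\cdots+m_{l}=n$. Every homomorphism $\rho:\pi\rightarrow\Isom^{+}(X)$ satisfies $|\chi(\rho)|\leq b_{n}^{(2)}(M;\pi)$.
\end{theorem}

We will construct representations $\alpha_{z}$ of $\pi$ which are Laurent polynomials in $z\in\CC^{\ast}$. For real $z>0$ they will have the signature of the spinor bundle. For $z$ in an arc of the unit circle they will be conjugate to unitary representations, with the same ranks as a multiple of $\lambda$. The next lemma carries information from the arc to the real axis. Related statements on the generic rank of a polynomial matrix appear in \cite{Ja19}.

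\begin{lemma}
\label{Lemma: generic rank}Let $A(z)$ be a Laurent polynomial whose coefficients are $a\times b$ matrices over $\cN$. Suppose that $\rk A(z)\geq R$ for infinitely many $z\in\CC^{\ast}$. Then, for every $\delta>0$, we have $\rk A(w)>R-\delta$ for all but finitely many $w\in\CC^{\ast}$.
\end{lemma}

\begin{proof}
After multiplication by a power of $z$, we may assume that $A(z)$ is a polynomial, of degree at most $d$. Let $T_{p}$ be the operator of multiplication by $A(z)$, from $L^{2}(\cN)^{b}$-valued polynomials of degree less than $p$ to $L^{2}(\cN)^{a}$-valued polynomials of degree less than $p+d$. It is given by a matrix over $\cN$.

Evaluation at $p$ distinct points $z_{1},\ldots,z_{p}$ is invertible on the source of $T_{p}$. In these coordinates, $T_{p}$ followed by evaluation at the same points is the direct sum of the $A(z_{i})$. Evaluation at $p+d$ distinct points $w_{1},\ldots,w_{p+d}$ is invertible on the target of $T_{p}$, and $T_{p}$ followed by this evaluation factors through the direct sum of the $A(w_{j})$. Hence
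\[
\sum_{i=1}^{p}\rk A(z_{i})\leq\rk T_{p}\leq\sum_{j=1}^{p+d}\rk A(w_{j}).
\]
If $\rk A(w)\leq R-\delta$ held for infinitely many $w$, we would obtain $pR\leq(p+d)(R-\delta)$ for every $p$. This fails for large $p$.
\end{proof}

By Lemma \ref{Lemma: lift}, we may assume that $\rho$ is lifted to a homomorphism, still denoted by $\rho$, with values in
\[
G=\Spin^{0}(\RR^{2m_{1},1})\times\cdots\times\Spin^{0}(\RR^{2m_{l},1}).
\]

\begin{step}
\label{Step: bending}There exist a cocompact lattice $\Lambda<G$, a self-adjoint involution $J$ of some $\CC^{k}$, a continuous representation $\theta:G\rightarrow U(J)$, and representations $\theta_{z}:\Lambda\rightarrow\mathrm{GL}_{k}(\CC)$, for $z\in\CC^{\ast}$, such that:
\begin{enumerate}
\item[(a)] $\theta_{z}(g)$ is a Laurent polynomial in $z$ for each $g\in\Lambda$, and $\theta_{1}=\theta|_{\Lambda}$;
\item[(b)] $\theta_{z}(\Lambda)\subset U(J)$ for real $z>0$;
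\item[(c)] $\theta_{z}$ is conjugate to a unitary representation for all $z$ in an open arc of the unit circle;
\item[(d)] $\ch V_{\theta\circ\rho}^{+}-\ch V_{\theta\circ\rho}^{-}=\pm k2^{-n}e(T_{\rho})$.
\end{enumerate}
\end{step}

\begin{proof}
We first treat one factor $\HH^{2m}$, with $m\in\{1,2\}$. It contains a compact right-angled polytope $P$, namely the regular right-angled pentagon or $120$-cell. Let $\nu_{1},\ldots,\nu_{r}\in\RR^{2m,1}$ be the outer unit normals of its facets. We call $i$ and $j$ adjacent if the corresponding facets are distinct and meet, in which case $\nu_{i}$ and $\nu_{j}$ are orthogonal. By Poincar\'{e}'s polyhedron theorem, the reflections in the facets generate a discrete cocompact group $W$. Its defining relations say that the generators are involutions and that adjacent generators commute.

Let $\widehat{W}$ be the group generated by $s_{1},\ldots,s_{r}$ and a central element $\zeta$, subject to the relations
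\[
\zeta^{2}=s_{i}^{2}=1,\qquad s_{i}s_{j}=\zeta s_{j}s_{i}\quad\text{for }i,j\text{ adjacent}.
\]
Thus $\widehat{W}/\langle\zeta\rangle=W$. Let $\Lambda$ be the subgroup of words of even length in the $s_{i}$, which contains $\zeta$.

Set $E=\RR^{2m,1}\oplus\RR^{0,r}$, and let $\mu_{1},\ldots,\mu_{r}$ be an orthogonal basis of the second summand with $B(\mu_{i},\mu_{i})=-1$. Let $V$ and $J$ be associated to $E$ as in Section \ref{Section: spinors}, and let $\theta$ be the action of $\Spin^{0}(\RR^{2m,1})\subset\Spin^{0}(E)$ on $V$. In $E\otimes\CC$, consider the vectors
\[
v_{i}(z)=\frac{z+z^{-1}}{2}\,\nu_{i}+\frac{z-z^{-1}}{2}\,\mu_{i}.
\]
They satisfy $B(v_{i}(z),v_{i}(z))=1$, and $B(v_{i}(z),v_{j}(z))=0$ for adjacent $i,j$. In the Clifford algebra they therefore have square $1$, and adjacent ones anticommute. So the assignments
\[
s_{i}\mapsto v_{i}(z),\qquad\zeta\mapsto-1
\]
define a homomorphism $\theta_{z}:\widehat{W}\rightarrow V^{\times}$, whose values are Laurent polynomials in $z$. (For real $z$, this lifts a bending deformation along all walls at once. Families of Gram matrices of this kind are used in \cite{DGK18}.)

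For $z=1$ we have $v_{i}(1)=\nu_{i}$. The unit spacelike vectors of $\RR^{2m,1}$ form a connected set, so a product of an even number of them lies in $\Spin^{0}(\RR^{2m,1})$. It acts on $\RR^{2m,1}$ as the product of the corresponding reflections. An element of $\Lambda$ in the kernel of $\theta_{1}$ thus has trivial image in $W$, and so equals $1$ or $\zeta$. Since $\theta_{1}(\zeta)=-1$, we see that $\theta_{1}$ identifies $\Lambda$ with the full preimage of the orientation preserving subgroup of $W$. This is a cocompact lattice, and (a) holds.

For real $z>0$, the $v_{i}(z)$ are unit vectors of $E$. By Lemma \ref{Lemma: form}, each of them changes the sign of the form defined by $J$. Words of even length preserve this form, which is (b).

For $z=e^{i\phi}$, we have $v_{j}(z)=\cos\phi\,\nu_{j}+i\sin\phi\,\mu_{j}$. The Gram matrix of these vectors is the real matrix
\[
\cos^{2}\phi\,\bigl(B(\nu_{j},\nu_{j^{\prime}})\bigr)_{j,j^{\prime}}+\sin^{2}\phi\,\mathrm{Id},
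\]
which is positive definite when $\phi$ is close to $\pi/2$. Their real span is then a Euclidean space of dimension $r$, whose Clifford algebra maps to $V$. The image of $\theta_{z}$ lies in the image of the compact group $\mathrm{Pin}(r)$ under this map. It therefore preserves a positive definite Hermitian form on $V$, which is (c).

For the product $X$, let $\Lambda$ be the product of the lattices of the factors. Take the tensor products of their spaces $V_{j}$, of their involutions, and of their representations $\theta$ and $\theta_{z}$, with the same $z$ in all factors. Properties (a), (b) and (c) persist, the last one on a small enough arc around $z=i$.

Finally, the tangent space of $\HH^{2m_{j}}$ at any point is a maximal positive subspace of the space $E$ of the $j$-th factor. So the positive part of the $j$-th flat bundle is the $j$-th summand $T_{j}$ of $T_{\rho}$. The virtual bundle $V_{\theta\circ\rho}^{+}-V_{\theta\circ\rho}^{-}$ is the product of the corresponding virtual bundles of the factors. By Proposition \ref{Prop: character}, its Chern character is
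\[
\pm\prod_{j=1}^{l}\frac{\dim V_{j}}{2^{m_{j}}}\,e(T_{j})=\pm\frac{k}{2^{n}}\,e(T_{\rho}),
\]
all other terms having degree greater than $\dim M$. This is (d).
\end{proof}

The group $\rho(\pi)$ need not be discrete, and has no reason to lie in $\Lambda$. We transfer the deformation to $\pi$ through its action on $Y=G/\Lambda$, which preserves the Haar probability measure. Write $\gamma y$ for $\rho(\gamma)y$. Let
\[
\cN=L^{\infty}(Y)\rtimes\pi
\]
be the crossed product von Neumann algebra. It contains unitaries $u_{\gamma}$ such that $u_{\gamma}^{-1}\varphi u_{\gamma}=\varphi\circ\gamma$ for $\varphi\in L^{\infty}(Y)$. Its trace is given by $\tau(\varphi)=\int_{Y}\varphi$ and $\tau(u_{\gamma}\varphi)=0$ for $\gamma\neq1$.

As $\Lambda$ is cocompact, there is a Borel section $s:Y\rightarrow G$ with relatively compact image. Set
\[
c(\gamma,y)=s(\gamma y)^{-1}\rho(\gamma)s(y)\in\Lambda.
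\]
We have $c(\gamma\gamma^{\prime},y)=c(\gamma,\gamma^{\prime}y)\,c(\gamma^{\prime},y)$. For fixed $\gamma$, the function $c(\gamma,\cdot)$ takes its values in a compact subset of the discrete group $\Lambda$, so it takes finitely many values. Consequently
\[
\alpha_{z}(\gamma)=u_{\gamma}\cdot\theta_{z}(c(\gamma,\cdot))
\]
defines a homomorphism $\alpha_{z}:\pi\rightarrow\mathrm{GL}_{k}(\cN)$, and each $\alpha_{z}(\gamma)$ is a Laurent polynomial in $z$ whose coefficients are matrices over $\cN$.

\begin{step}
\label{Step: real}For every real $z>0$, we have $k\,|\chi(\rho)|\leq b_{n}(\alpha_{z})$.
\end{step}

\begin{proof}
By (b), the representations $\alpha_{z}$, for $z>0$, form a smooth path with values in $U(J,\cN)$. By Proposition \ref{Prop: signature}(2), they all have the same signature.

The function $S(y)=\theta(s(y))$ is bounded, has bounded inverse, and takes its values in $U(J)$. It is therefore an element of $U(J,\cN)$. By (a),
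\[
\alpha_{1}(\gamma)=u_{\gamma}\,(S\circ\gamma)^{-1}\,\theta(\rho(\gamma))\,S=S^{-1}\bigl(\theta(\rho(\gamma))\otimes u_{\gamma}\bigr)S.
\]
Parts (2) and (3) of Proposition \ref{Prop: signature}, together with (d), give
\[
|\sign(\alpha_{z})|=|\sign(\alpha_{1})|=k\,|\chi(\rho)|.
\]
We conclude by part (1) of the same proposition.
\end{proof}

\begin{step}
\label{Step: unitary}If $z$ lies in the arc given by (c), then $\rk\alpha_{z}(A)=k\cdot\rk\lambda(A)$ for every matrix $A$ over $\CC\pi$.
\end{step}

\begin{proof}
Conjugating by a constant matrix does not change ranks, so we may assume that $\theta_{z}$ is unitary. Then $\alpha_{z}$ is unitary as well, and extends to a $\ast$-homomorphism on $\CC\pi$. By the definition of $\tau$, the trace $(\mathrm{Tr}\otimes\tau)(\alpha_{z}(\gamma))$ equals $k$ if $\gamma=1$ and $0$ otherwise. The moments of $\alpha_{z}(A)^{\ast}\alpha_{z}(A)$ are therefore $k$ times those of $\lambda(A)^{\ast}\lambda(A)$. The same relation then holds between the ranks.
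\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: products}]
Let $\delta>0$. By Step \ref{Step: unitary}, Lemma \ref{Lemma: generic rank} applies to the Laurent polynomials $\alpha_{z}(D_{q})$ with $R=k\cdot\rk\lambda(D_{q})$. Hence there is a real number $z>0$ such that
\[
\rk\alpha_{z}(D_{q})>k\cdot\rk\lambda(D_{q})-\delta\qquad\text{for }q=n-1\text{ and }q=n.
\]
For this $z$, Step \ref{Step: real} and (\ref{Equ: Betti}) give
\[
k\,|\chi(\rho)|\leq b_{n}(\alpha_{z})\leq k\,b_{n}^{(2)}(M;\pi)+2\delta.
\]
Letting $\delta$ tend to $0$ proves Theorem \ref{Thm: products}, and with it case (2) of the Main Theorem.
\end{proof}

\end{document}
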